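\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title[Heegaard triples and 3--dimensional polyhedra]{Heegaard triples and the homeomorphism problem for 3--dimensional polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The irreducible Heegaard splittings of a closed non-Haken hyperbolic 3--manifold are finite in number and can be classified by an algorithm. We prove that algorithmic classification becomes impossible when three handlebodies are glued along a surface: there is a genus in which no algorithm decides whether a trisection diagram is equivalent to a standard one. It follows that the homeomorphism problem for finite 3--dimensional simplicial complexes is unsolvable. For complexes, this lowers the dimension in Markov's theorem from four to three, which is best possible. We also prove that, for all but finitely many Heegaard splittings of a closed non-Haken hyperbolic 3--manifold, the action of the Goeritz group on handlebodies has unsolvable orbit problem.
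\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Heegaard splitting is a pair of handlebodies with a common boundary surface, and a \emph{Heegaard triple} $T=(U,V,W)$ is an ordered triple of handlebodies with a common boundary surface. Two splittings, or two triples, are \emph{equivalent} if there is a homeomorphism between their surfaces that extends over each of the corresponding handlebodies. Both kinds of objects are specified by finitely many curves on a surface, so one can ask for an algorithm that classifies them.

For splittings there is a long line of positive results. Haken \cite{H}, Waldhausen \cite{W}, and Bonahon and Otal \cite{BO} showed that every splitting of a connected sum of lens spaces and copies of $S^1\times S^2$ is a connected sum of genus one splittings. Li \cite{L} proved that a closed orientable non-Haken 3--manifold has only finitely many irreducible splittings up to isotopy. In the hyperbolic case, Colding and Gabai \cite{CG} made this theorem effective, and Colding, Gabai and Ketover \cite{CGK} gave an algorithm that lists these splittings without repetition. See also \cite{J1} for manifolds with boundary.

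The main theorem of this paper says that this kind of classification stops at two handlebodies. It fails for three even if every two of them form a splitting of the simplest type. Following Gay and Kirby \cite{GK}, we call a triple a \emph{trisection} if the union of any two of its handlebodies is $S^3$ or a connected sum of copies of $S^1\times S^2$. We say a trisection is \emph{standard} if it is equivalent to a connected sum of genus one trisections.

\begin{theorem}\label{main}
There is a standard trisection $T$ such that no algorithm decides whether a given trisection of the same genus is equivalent to $T$. In this genus there is also no algorithm that decides whether a given trisection is standard.
\end{theorem}

By contrast, one can decide whether a Heegaard splitting is a connected sum of genus one splittings. By the results quoted above, this depends only on the 3--manifold, and the manifolds in question can be recognized \cite{Ku}.

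The union $P(T)=U\cup V\cup W$ is a 3--dimensional polyhedron, and Theorem~\ref{main} answers a basic question about such spaces. The homeomorphism problem is solvable for finite complexes of dimension two \cite{Wh, OWW} and for closed oriented 3--manifolds \cite{Ku}. Markov \cite{Ma} proved that it is unsolvable for 4--manifolds, see \cite{FHK} for a recent account. To our knowledge, the case of 3--dimensional complexes has remained open.

\begin{corollary}\label{Cpoly}
There is a finite simply connected 3--dimensional simplicial complex $P$ such that no algorithm decides whether a given finite 3--dimensional simplicial complex is homeomorphic to $P$. The same is true for PL homeomorphism.
\end{corollary}

The complexes in the proof are manifolds except along one closed surface, where three sheets meet.

The same phenomenon occurs in every closed hyperbolic 3--manifold. The \emph{Goeritz group} of a splitting $M=U\cup_\Sigma V$ consists of the mapping classes of $\Sigma$ that extend over both $U$ and $V$. The \emph{orbit problem} of the splitting asks, for two given handlebodies $W$ and $W'$ bounded by $\Sigma$, whether some element of the Goeritz group takes $W$ to $W'$.

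\begin{theorem}\label{Thyp}
Let $M$ be a closed orientable hyperbolic 3--manifold.
\begin{enumerate}
\item Every Heegaard splitting of $M$ has unsolvable orbit problem after sufficiently many stabilizations.
\item If $M$ is non-Haken, then all but finitely many Heegaard splittings of $M$, up to isotopy, have unsolvable orbit problem.
\end{enumerate}
In both cases the problem remains unsolvable if the input is restricted to handlebodies $W$ with $U\cup W\cong M$.
\end{theorem}

Thus the splittings of a non-Haken hyperbolic manifold can be classified one at a time, but pairs of its splittings with a common handlebody cannot be classified up to equivalence. We do not settle the classification of Heegaard splittings of Haken manifolds. Our proof uses that $\pi_1(U\cup V\cup W)$ can be any finitely presented group, and this has no analogue for two handlebodies.

Here is an outline of the argument. A trisection $T$ determines a closed 4--manifold $X(T)$, but $X(T)$ determines $T$ only up to stabilization \cite{GK}. So Markov's theorem does not imply Theorem~\ref{main}. In Markov's construction, a proof that a word $w$ is trivial in a group gives a sequence of handle slides. Each slide may cost some stabilizations, and the number of slides has no computable bound. The task is to realize all of these sequences with one fixed number of stabilizations.

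In \cite[Corollary 1.2]{L}, a uniform bound on stabilizations comes from a finite list of splittings. We obtain a uniform bound from a finite list of generators of a group. We record $w$ by sliding the two feet of a 1--handle around two disjoint subsurfaces. These motions form a product $F\times F$ of free groups, and the motions coming from trivial words lie in a finitely generated subgroup, the one discovered by Mihailova \cite{Mi}. Each generator of this subgroup becomes a symmetry of two of the handlebodies, and of a compression body in the third, after finitely many stabilizations. Symmetries can be composed without further stabilization, so one surface works for the whole subgroup. Besides Mihailova's subgroup, we borrow the doubling of a link by its meridians from Markov's proof, and the passage from framed links to triples from \cite{OS, GK}. We make no estimate of the resulting genus.

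Section~\ref{Striple} relates triples to framed links and proves the uniform stabilization result. Section~\ref{Sdouble} treats doubled links, and section~\ref{Sslide} contains the key construction. Theorem~\ref{main} and Corollary~\ref{Cpoly} are proved in section~\ref{Smain}, and Theorem~\ref{Thyp} is proved in section~\ref{Shyp}.

\section{Heegaard triples and framed links}\label{Striple}

\begin{notation}
All 3--manifolds are compact, connected and oriented, and we work in the PL category. We write $I=[0,1]$, $\eta(X)$ for a closed regular neighborhood of $X$, $\Mod(\Sigma)$ for the mapping class group of $\Sigma$, and $\ncl{X}$ for the normal closure of $X$. For a triple $T$ we put $\pi(T)=\pi_1(P(T))$. The homeomorphisms that we construct preserve orientation, and our obstructions apply to all homeomorphisms. So the theorems hold whether or not equivalences are required to preserve orientation.
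\end{notation}

We identify two handlebodies bounded by $\Sigma$ if the same curves in $\Sigma$ bound disks in them. Such a handlebody is specified by a \emph{cut system}, that is, the boundary of a system of disks cutting it into a ball. An algorithm receives a triple as three cut systems in a triangulated surface. A homeomorphism $f$ of $\Sigma$ takes a handlebody $W$ to the handlebody $f(W)$ specified by the image of a cut system. If $\Sigma$ lies in a 3--manifold, we use the same notation for homeomorphisms of the 3--manifold that preserve $\Sigma$.

There are three genus one triples in which two of the handlebodies have the same meridian and the meridian of the third meets it once. Taking a connected sum with one of these is a \emph{stabilization}. It is of the \emph{first type} if the common meridian belongs to $V$ and $W$. Stabilizations of a given type take equivalent triples to equivalent triples. They do not change $\pi(T)$, and they take trisections to trisections. A stabilization of the first type stabilizes the splittings $(U,V)$ and $(U,W)$, and adds a summand $S^1\times S^2$ to $V\cup W$.

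We use the Reidemeister--Singer theorem in the following form, see \cite{S}.

\begin{theorem}\label{TRS}
The stabilization of a Heegaard splitting is unique up to isotopy. If two Heegaard splittings of a 3--manifold induce the same partition of the boundary components, then they have stabilizations that are isotopic by an isotopy fixing the boundary.
\end{theorem}

For the rest of this section, $Y$ is a handlebody and $L$ is a framed link in the interior of $Y$.

\begin{definition}\label{Dsplit}
A \emph{splitting} of $(Y,L)$ is a Heegaard splitting $C\cup_\Sigma V^\circ$ of the exterior of $L$ in $Y$, where $C$ and $V^\circ$ are compression bodies with $\partial_-C=\partial Y$ and $\partial_-V^\circ=\partial\eta(L)$. We denote it by $\Sigma$. It determines two handlebodies bounded by $\Sigma$: the handlebody $V=V^\circ\cup\eta(L)$, and the \emph{surgered handlebody} $W$ obtained from $V$ by surgery on $L$.

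Splittings $\Sigma$ of $(Y,L)$ and $\Sigma'$ of $(Y,L')$, with surgered handlebodies $W$ and $W'$, are \emph{equivalent} if some homeomorphism of $Y$ is the identity on $\partial Y$, takes $\Sigma$ to $\Sigma'$, and takes $W$ to $W'$. The homeomorphism need not take $L$ to $L'$.
\end{definition}

Every $(Y,L)$ has a splitting. We stabilize a splitting by adding a trivial handle in a small ball away from $L$. This changes $V$ and $W$ in the same way, by a boundary connected sum with the same solid torus. Hence the stabilizations of equivalent splittings are equivalent. We write $\Sigma_k$ for the result of $k$ stabilizations of $\Sigma$, and $W_k$ for its surgered handlebody. Two splittings are \emph{stably equivalent} if they have equivalent stabilizations. This is an equivalence relation.

\begin{lemma}\label{Ltriple}
Let $M=U_0\cup Y$ be a Heegaard splitting and let $\Sigma$ be a splitting of $(Y,L)$. Then $U=U_0\cup C$ is a handlebody, and the triple $T=(U,V,W)$ has the following properties.
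\begin{enumerate}
\item $U\cup V=M$, and $U\cup W$ is obtained from $M$ by surgery on $L$.
\item $V\cup W$ is $S^3$ or a connected sum of copies of $S^1\times S^2$.
\item $\pi(T)$ is the quotient of $\pi_1(M)$ by the normal closure of the components of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The manifold $U$ is obtained from $U_0$ by adding a collar and 1--handles, and part (1) holds by definition. Suppose $L$ has $c$ components and $\Sigma$ has genus $g$. Then $V$ is obtained by attaching 1--handles to $\eta(L)$, and $W$ is obtained by attaching the same 1--handles to the surgery solid tori. Since a framing curve meets the meridian once, $(V,W)$ is a connected sum of $c$ genus one splittings of $S^3$ and $g-c$ genus one splittings of $S^1\times S^2$. This gives (2). It also shows that $W$ has a cut system consisting of $g-c$ curves that bound disks in $V$ and $c$ curves that are isotopic in $V$ to the components of $L$. This gives (3).
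\end{proof}

Two framed links in a 3--manifold are \emph{slide equivalent} if they are related by isotopies and handle slides in that manifold. The next lemma is a relative version of a standard argument, compare \cite[Section 4]{OS} and \cite{GK}.

\begin{lemma}\label{Lstable}
If $L$ and $L'$ are slide equivalent in $Y$, then every splitting of $(Y,L)$ is stably equivalent to every splitting of $(Y,L')$.
\end{lemma}
\begin{proof}
If $L$ and $L'$ are isotopic, this is Theorem~\ref{TRS} applied to the link exterior. So it suffices to consider one handle slide, and to find one surface that is a splitting for both links with the same surgered handlebody.

Suppose $L'$ is obtained by sliding $K_1$ over $K_2$, and call the new component $K_3$. The curves $K_1$, $K_2$ and $K_3$ bound a pair of pants $Q$ which is disjoint from the other components and induces all three framings. Let $J$ be the genus two handlebody $\eta(Q)$. For $i=1,3$, the exterior of $K_i\cup K_2$ in $J$ is a compression body with positive boundary $\partial J$. Push $Q$ to one side so that it lies in $\partial J$. The copies of $K_i$ and $K_2$ form a cut system for the handlebody obtained from $J$ by surgery on $K_i\cup K_2$. If two boundary curves of a pair of pants bound disks in a handlebody, then so does the third. Hence $i=1$ and $i=3$ give the same handlebody bounded by $\partial J$.

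Now remove from $Y$ the interiors of $J$ and of small neighborhoods of the other components of $L$. Choose a Heegaard surface $\Sigma$ of the resulting manifold that separates $\partial Y$ from all the other boundary components. Then $\Sigma$ is a splitting of both $(Y,L)$ and $(Y,L')$. The two surgered handlebodies are obtained from the same compression body by filling its negative boundary with the same handlebodies, so they are equal.
\end{proof}

\begin{proposition}\label{Puniform}
Let $\Sigma$ be a splitting of $(Y,L)$.
\begin{enumerate}
\item Let $f$ be a homeomorphism of $Y$. For all large $k$, there is a homeomorphism of $Y$ that agrees with $f$ on $\partial Y$ and preserves $\Sigma_k$.
\item Let $\Lambda$ be a finitely generated subgroup of $\Mod(\partial Y)$. Suppose each element of $\Lambda$ extends to a homeomorphism $f$ of $Y$ such that $f(L)$ is slide equivalent to $L$. Then there is a number $k_0$ such that, for $k\ge k_0$, every element of $\Lambda$ extends to a homeomorphism of $Y$ that preserves both $\Sigma_k$ and $W_k$.
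\end{enumerate}
\end{proposition}
\begin{proof}
Both $\Sigma$ and $f(\Sigma)$ are Heegaard surfaces of $Y$. By Theorem~\ref{TRS}, for all large $k$ there is a homeomorphism $h$ of $Y$ that is the identity on $\partial Y$ and takes $f(\Sigma_k)$ to $\Sigma_k$. Then $h\circ f$ satisfies (1).

For (2), let $\Lambda_k$ be the set of classes in $\Mod(\partial Y)$ that extend to homeomorphisms of $Y$ preserving $\Sigma_k$ and $W_k$. This set is a subgroup. Let $\lambda$ be one of finitely many generators of $\Lambda$, and let $f$ be an extension of $\lambda$ as in the hypothesis. The surface $f(\Sigma)$ is a splitting of $(Y,f(L))$ with surgered handlebody $f(W)$. By Lemma~\ref{Lstable}, for all large $k$ there is a homeomorphism $h$ of $Y$ that is the identity on $\partial Y$ and takes $f(\Sigma_k)$ to $\Sigma_k$ and $f(W_k)$ to $W_k$. The homeomorphism $h\circ f$ shows that $\lambda\in\Lambda_k$. So if $k$ is large, $\Lambda_k$ contains all the generators, and therefore contains $\Lambda$.
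\end{proof}

\section{Doubled links}\label{Sdouble}

Let $L$ be a framed link in a 3--manifold $N$. Its \emph{double} $D(L)$ is obtained by adding a small $0$--framed meridian circle to each component. Surgery on a framed knot together with a $0$--framed meridian does not change the 3--manifold, by the slam-dunk move \cite[Section 5.3]{GS}. Hence surgery on $D(L)$ gives back $N$.

A component of a link is \emph{trivial} if it is an unknot in a ball that is disjoint from the other components. The following lemma is the usual Kirby calculus behind Markov's theorem. We include the proof because we need the slides to take place in $N$, with no blow-ups or other moves.

\begin{lemma}\label{Lhomotopy}
Let $R$ be a framed link in $N$ having a trivial component $e$ with framing $1$. Let $K$ and $K'$ be framed knots in $N-R$ that represent conjugate elements of $\pi_1(N)/\ncl{R}$. Then $D(R\cup K)$ and $D(R\cup K')$ are slide equivalent in $N$.
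\end{lemma}
\begin{proof}
We keep $D(R)$ fixed. For a framed knot $K$ disjoint from $D(R)$, let $m$ be its small $0$--framed meridian, and let $[K]$ be the slide equivalence class of $D(R)\cup K\cup m$.

Suppose a strand of a component of $D(R)$ is close to a strand of $K$. Move $m$ along $K$ to this place and slide the first strand over $m$. The effect is to pass the two strands through each other. Since $m$ is $0$--framed and links only $K$, the framing of the component of $D(R)$ is unchanged, and $m$ is still a small meridian of $K$. Therefore $[K]$ depends only on the isotopy class of $K$ as a framed knot in $N$.

If we slide $K$ over $e$, we get a knot which is isotopic to $K$ in $N$ and whose framing is larger by one. So $[K]$ does not depend on the framing of $K$. Next, sliding a strand of $K$ over $m$ passes this strand through a nearby strand of $K$, and otherwise affects only the framing. So $[K]$ depends only on the free homotopy class of $K$ in $N$.

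Finally, by sliding $K$ over a component of $R$ along a suitable band, we can multiply the class of $K$ in $\pi_1(N)$ by any conjugate of that component or of its inverse. Hence $[K]$ depends only on the conjugacy class of $K$ in $\pi_1(N)/\ncl{R}$.
\end{proof}

The next lemma is needed only to make the trisection in Theorem~\ref{main} standard. We first recall some facts from \cite{GK}, see also \cite{MSZ}. A trisection $T$ determines a smooth closed 4--manifold $X(T)$, which is unchanged by stabilization and takes connected sums to connected sums. If $X(T)$ and $X(T')$ are diffeomorphic as oriented manifolds, then $T$ and $T'$ become equivalent after stabilizations of the three types. Both $\CP$ and $\CPb$ have genus one trisections. Suppose $T$ is a trisection that arises from a link $L$ in $M=\#^nS^1\times S^2$ as in Lemma~\ref{Ltriple}. Then $X(T)$ is obtained from $\natural^nS^1\times B^3$ by attaching 2--handles along $L$, followed by 3--handles and a 4--handle. By \cite{LP}, the result does not depend on how the 3--handles and the 4--handle are attached.

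\begin{lemma}\label{Lstandard}
Let $M=\#^nS^1\times S^2$, and let $L\subset M$ be a framed link whose components normally generate $\pi_1(M)$. Suppose $L$ has a trivial component $e$ with framing $1$ and $n$ further trivial components. Let $T$ be a triple that arises from $D(L)$ as in Lemma~\ref{Ltriple}. Then $T$ is a trisection, and it becomes standard after finitely many stabilizations.
\end{lemma}
\begin{proof}
Surgery on $D(L)$ gives $M$, so $T$ is a trisection by Lemma~\ref{Ltriple}. We apply Lemma~\ref{Lhomotopy} in $M$, to one component at a time. The $n$ further trivial components are not needed to normally generate $\pi_1(M)$. So we can replace them by standard curves $\gamma_1,\dots,\gamma_n$, where $\gamma_i$ runs once over the $i$--th 1--handle and misses the others. As the $\gamma_i$ generate $\pi_1(M)$, we can then replace each remaining component other than $e$ by a trivial $0$--framed component.

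In the resulting handle decomposition of $X(T)$, each $\gamma_i$ cancels a 1--handle. Its meridian becomes a trivial $0$--framed component, which cancels a 3--handle. What is left is a split union of Hopf links, one with framings $(1,0)$ and the others with framings $(0,0)$. Thus $X(T)$ is the connected sum of $\CP\#\CPb$ with copies of $S^2\times S^2$. This is a connected sum of copies of $\CP$ and $\CPb$, see \cite[Section 5.1]{GS}, so it has a standard trisection. The trisection $T$ has a common stabilization with this one, and stabilizations of a standard trisection are standard.
\end{proof}

\section{Sliding the feet of a 1--handle}\label{Sslide}

This section is devoted to the following proposition. In its statement, $1$ also denotes the empty word.

\begin{proposition}\label{Pkey}
Let $M$ be a closed 3--manifold and let $q\colon\pi_1(M)\to G$ be an epimorphism onto a finitely presented group. Fix a finite generating set of $G$ and an element $z\in G$. Then there are a Heegaard splitting $M=U\cup_\Sigma V$ and an algorithm that assigns to each word $w$ in the generators a handlebody $W_w$ bounded by $\Sigma$, such that the triples $T_w=(U,V,W_w)$ have the following properties.
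\begin{enumerate}
\item $U\cup W_w\cong M$, and $V\cup W_w$ is $S^3$ or a connected sum of copies of $S^1\times S^2$.
\item The kernel of the epimorphism $\pi_1(M)\to\pi(T_w)$ is $q^{-1}(\ncl{wz})$. In particular, $\pi(T_w)\cong G/\ncl{wz}$.
\item If $w=1$ in $G$, then $T_w$ is equivalent to $T_1$.
\item If $M$ is a connected sum of copies of $S^1\times S^2$ and $\ncl{z}=G$, then $T_1$ is a trisection that becomes standard after finitely many stabilizations.
\end{enumerate}
\end{proposition}
\begin{proof}
We divide the proof into five steps.

\medskip
\noindent\textbf{Step 1}. \emph{An action of $F\times F$.}
\medskip

Write $M=H_1\cup(\Sigma^*\times I)\cup H_2$, where $\Sigma^*$ is a Heegaard surface of positive genus and $H_1$, $H_2$ are handlebodies. Let $S$ be the complement of an open disk in $\Sigma^*$, and let $H$ be the closure of $M-(S\times I)$. Then $H$ is a handlebody, since it consists of $H_1$ and $H_2$ joined by a 1--handle. Choose a small disk $d$ with center $p$ in the interior of $S$, and put
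\[
Y=H\cup(d\times I),\qquad U_0=\overline{S-d}\times I .
\]
Both are handlebodies, so $M=U_0\cup Y$ is a Heegaard splitting. The two feet of the 1--handle $d\times I$ lie in the disjoint subsurfaces $S\times\{0\}$ and $S\times\{1\}$ of $\partial H$.

Choose a point $o\in\partial S$ and a path $\sigma$ from $o$ to $p$ in $S$. We use the arc $\{o\}\times I\subset\partial H$ as a base point, and we use $\sigma$ to identify the free group $F=\pi_1(S,o)$ with $\pi_1(S,p)$. The inclusions of $S\times\{0\}$ and $S\times\{1\}$ induce homomorphisms $i_0,i_1\colon F\to\pi_1(H)$. We have
\[
\pi_1(Y)=\pi_1(H)*\langle t\rangle ,
\]
where $t$ is the loop that follows $\sigma\times\{0\}$, then $\{p\}\times I$, and then the reverse of $\sigma\times\{1\}$. In $\pi_1(M)$, the loop $t$ is trivial, and $i_0$ and $i_1$ become the same homomorphism. This homomorphism is onto because $\Sigma^*$ is a Heegaard surface. Let $\rho\colon F\to G$ be its composition with $q$.

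Since $S$ has boundary, we can fix a trivialization of its tangent bundle. Given $(x,y)\in F\times F$, push the disk $d\times\{0\}$ around the loop $x^{-1}$ in $S\times\{0\}$, and push $d\times\{1\}$ around $y^{-1}$ in $S\times\{1\}$. Keep the disks parallel with respect to the trivialization, so that they return to their places by the identity. Extend this isotopy of $\partial H$ to an isotopy of $H$ supported in a thin collar of $\partial H$. Its final map extends by the identity over $d\times I$ to a homeomorphism $b_{x,y}$ of $Y$.

Disk pushing is defined on the fundamental group of the unit tangent bundle of $S$, see \cite[Section 4.2.5]{FM}, and the trivialization lifts $F$ to that group. The two pushes have disjoint supports. Hence restriction to $\partial Y$ defines a homomorphism
\[
\beta\colon F\times F\to\Mod(\partial Y),\qquad \beta(x,y)=[\,b_{x,y}|_{\partial Y}\,].
\]
The homeomorphism $b_{x,y}$ acts trivially on $\pi_1(H)$. It drags the two halves of $t$ along with the feet of the 1--handle, so
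\begin{equation}\label{Epush}
b_{x,y}(t)=i_0(x)^{-1}\,t\,i_1(y).
\end{equation}

\medskip
\noindent\textbf{Step 2}. \emph{The link.}
\medskip

The composition $\pi_1(H)\to\pi_1(M)\to G$ is onto. Its kernel is the normal closure of a finite set, because $G$ is finitely presented. Let $R$ be a framed link in the interior of $H$, disjoint from the collar used in Step 1, whose components normally generate this kernel. We include in $R$ a trivial component with framing $1$ and $n$ further trivial components, where $n$ is the rank of $\pi_1(M)$. Then
\[
\pi_1(Y)/\ncl{R}=G*\langle t\rangle ,
\]
and both $i_0(x)$ and $i_1(x)$ have image $\rho(x)$ in this group. Let $K$ be a framed knot in the interior of $Y$ that represents $tz\in G*\langle t\rangle$ and avoids $R$ and the balls around its trivial components. Put
\[
L=D(R\cup K).
\]
Since $b_{x,y}$ is the identity near $R$, we have $b_{x,y}(L)=D(R\cup b_{x,y}(K))$. By \eqref{Epush}, the knot $b_{x,y}(K)$ represents
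\begin{equation}\label{Eclass}
\rho(x)^{-1}\,t\,\rho(y)\,z\ \in\ G*\langle t\rangle .
\end{equation}

\medskip
\noindent\textbf{Step 3}. \emph{A finitely generated group of motions.}
\medskip

Consider the subgroup
\[
\Phi=\{(x,y)\in F\times F:\ \rho(y)=z\rho(x)z^{-1}\}.
\]
It is a conjugate of Mihailova's fiber product \cite{Mi}, and we recall why it is finitely generated. Choose $\zeta\in F$ with $\rho(\zeta)=z$. Let $x_1,\dots,x_l$ generate $F$, and let $r_1,\dots,r_m$ normally generate $\ker\rho$. The elements $(x_i,\zeta x_i\zeta^{-1})$ generate the group of all pairs $(x,\zeta x\zeta^{-1})$. The conjugates of the elements $(1,r_j)$ by such pairs generate $1\times\ker\rho$. Every element of $\Phi$ is the product of a pair $(x,\zeta x\zeta^{-1})$ and an element of $1\times\ker\rho$. So these $l+m$ elements generate $\Phi$.

If $(x,y)\in\Phi$, then the element \eqref{Eclass} equals $\rho(x)^{-1}(tz)\rho(x)$, which is conjugate to the class of $K$. By Lemma~\ref{Lhomotopy}, $b_{x,y}(L)$ is slide equivalent to $L$ in $Y$. Thus $\Lambda=\beta(\Phi)$ satisfies the hypothesis of part (2) of Proposition~\ref{Puniform}.

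\medskip
\noindent\textbf{Step 4}. \emph{The triples.}
\medskip

For each of the fixed generators $a$ of $G$, choose $y_a\in F$ with $\rho(y_a)=a$. Take any splitting of $(Y,L)$. By Proposition~\ref{Puniform}, after finitely many stabilizations we obtain a splitting $\Sigma$, with surgered handlebody $W$, that has the following two properties.
\begin{itemize}
\item[(a)] For each generator $a$, the class $\beta(1,y_a)$ extends to a homeomorphism $f_a$ of $Y$ that preserves $\Sigma$.
\item[(b)] Every element of $\beta(\Phi)$ extends to a homeomorphism of $Y$ that preserves $\Sigma$ and $W$.
\end{itemize}
Let $C$ and $V$ be as in Definition~\ref{Dsplit}, and let $U=U_0\cup C$. A homeomorphism of $Y$ that preserves $\Sigma$ preserves both $C$ and $V$, since only $C$ meets $\partial Y$.

For a word $w$, let $y_w\in F$ be the corresponding product of the $y_a^{\pm1}$, and let $f_w$ be the corresponding product of the $f_a^{\pm1}$. Then $\rho(y_w)=w$, and $f_w$ is a homeomorphism of $Y$ that extends $\beta(1,y_w)$ and preserves $\Sigma$. Define
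\[
W_w=f_w(W).
\]
In particular $W_1=W$. The cut systems for $U$, $V$ and $W$ and the finitely many PL homeomorphisms $f_a|_\Sigma$ do not depend on $w$. We get a cut system for $W_w$ by applying these homeomorphisms to the cut system of $W$, one letter at a time. This is the required algorithm.

\medskip
\noindent\textbf{Step 5}. \emph{Verification of the properties.}
\medskip

The surface $\Sigma$ is a splitting of $(Y,f_w(L))$ with surgered handlebody $W_w$. So $T_w$ is the triple that Lemma~\ref{Ltriple} associates with the link $f_w(L)$. This link is a double, so surgery on it gives back $M$. This proves (1).

The restrictions of $f_w$ and $b_{1,y_w}$ to $\partial Y$ are isotopic, and $\pi_1(\partial Y)\to\pi_1(Y)$ is onto. Hence the two homeomorphisms act in the same way on conjugacy classes in $\pi_1(Y)$. Consequently, the components of $f_w(L)$ have the same normal closure in $\pi_1(M)$ as those of $D(R\cup b_{1,y_w}(K))$. The meridians are null-homotopic. The normal closure of $R$ in $\pi_1(M)$ is $\ker q$. By \eqref{Eclass}, and because $t$ is trivial in $\pi_1(M)$, the image of $b_{1,y_w}(K)$ in $G$ is conjugate to $wz$. Now (2) follows from part (3) of Lemma~\ref{Ltriple}.

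Suppose $w=1$ in $G$. Then $(1,y_w)\in\Phi$. By (b), the class $\beta(1,y_w)$ extends to a homeomorphism $\theta$ of $Y$ that preserves $\Sigma$ and $W$. After an isotopy supported in a collar of $\partial Y$, we may assume that $\theta$ and $f_w$ agree on $\partial Y$. Then $f_w\circ\theta^{-1}$ is the identity on $\partial Y$, so it extends by the identity over $U_0$. The resulting homeomorphism of $M$ preserves $U$ and $V$, and it takes $W$ to $f_w(W)=W_w$. This proves (3).

Finally, suppose $M=\#^nS^1\times S^2$ and $\ncl{z}=G$. Then the components of $R\cup K$ normally generate $\pi_1(M)$, and (4) follows from Lemma~\ref{Lstandard}.
\end{proof}

\begin{remark}\label{Rstab}
Properties (1), (2) and (3) persist if we apply the same number of stabilizations of the first type to every $T_w$. Hence they hold for every stabilization of the splitting $M=U\cup_\Sigma V$.
\end{remark}

\section{Proof of the main theorem}\label{Smain}

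By the theorem of Novikov and Boone, there is a finitely presented group $\Gamma$ with unsolvable word problem. We need the construction of Adian and Rabin in the following form. See \cite{Mil} for both results.

\begin{theorem}[Lemma 3.6 of \cite{Mil}]\label{TAR}
Let $\Gamma$ be a finitely presented group with generators $u_1,\dots,u_l$, and let $w$ be a word in these generators. Let $\Gamma_w$ be obtained from $\Gamma$ by adding three generators $a,b,c$ and the relations
\begin{align*}
a^{-1}ba&=c^{-1}b^{-1}cbc,\\
a^{-2}b^{-1}aba^2&=c^{-2}b^{-1}cbc^2,\\
a^{-3}[w,b]a^3&=c^{-3}bc^3,\\
a^{-(3+i)}u_iba^{3+i}&=c^{-(3+i)}bc^{3+i}\qquad(i=1,\dots,l).
\end{align*}
If $w=1$ in $\Gamma$, then $\Gamma_w$ is trivial. If $w\ne1$ in $\Gamma$, then $\Gamma$ embeds in $\Gamma_w$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\Gamma$ with unsolvable word problem. In the presentation of $\Gamma_w$, replace the word $w$ by a new generator $s$. This defines a finitely presented group $G$ which does not depend on $w$. Put $z=s^{-1}$. For every word $w$ in $u_1,\dots,u_l$ we have
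\[
G/\ncl{wz}\cong\Gamma_w .
\]
Taking $w$ to be the empty word shows that $\ncl{z}=G$. Moreover, the relations of $\Gamma$ hold in $G$, so $w=1$ in $\Gamma$ implies $w=1$ in $G$.

The group $G$ has $n=l+4$ generators, so it is a quotient of the fundamental group of $M=\#^nS^1\times S^2$. Let $T_w$ be the triples given by Proposition~\ref{Pkey}. By part (1) of the proposition, they are trisections, all of the same genus. By part (4), there is a finite sequence of stabilizations that makes $T_1$ standard. Apply this one sequence to every $T_w$, call the result $T_w'$, and put $T=T_1'$. The trisection $T_w'$ can be computed from $w$, and $\pi(T_w')\cong\Gamma_w$. In particular, $\pi(T)$ is trivial.

If $w=1$ in $\Gamma$, then by part (3) of the proposition $T_w'$ is equivalent to $T$, and so it is standard.

If $w\ne1$ in $\Gamma$, then $\pi(T_w')$ contains $\Gamma$. The group $\Gamma$ is not free, as its word problem is unsolvable. So $\pi(T_w')$ is not free. For a genus one trisection, the group $\pi$ is trivial or infinite cyclic, and hence it is free for every standard trisection. Therefore $T_w'$ is not standard, and in particular it is not equivalent to $T$.

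An algorithm for either problem in the theorem would thus solve the word problem in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cpoly}]
From a triple one can compute a triangulation of its polyhedron. Triangulate the surface so that the three cut systems are subcomplexes. For each cut system, attach a collar to the surface, then attach a 2--handle along each curve, and then a 3--handle. Equivalent triples give PL homeomorphic complexes.

Let $P=P(T)$, where $T$ is the trisection above. Then $P$ is simply connected. If $w=1$ in $\Gamma$, then $P(T_w')$ is PL homeomorphic to $P$. If $w\ne 1$ in $\Gamma$, then $P(T_w')$ is not simply connected, so it is not homeomorphic to $P$. An algorithm that recognizes $P$, in either category, would therefore solve the word problem in $\Gamma$.
\end{proof}

\section{Hyperbolic and non-Haken 3--manifolds}\label{Shyp}

We now apply Proposition~\ref{Pkey} to a closed orientable hyperbolic 3--manifold $M$. Two properties of $\pi_1(M)$ are used. First, $\mathrm{Out}(\pi_1(M))$ is finite, by Mostow rigidity. Second, $\pi_1(M)$ is a non-elementary hyperbolic group, so by a theorem of Olshanskii \cite{Ol} every countable group embeds in a quotient of $\pi_1(M)$.

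\begin{lemma}\label{Lquot}
The group $\pi_1(M)$ has a finitely presented quotient with unsolvable word problem.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a finitely presented group with unsolvable word problem, and embed $\Gamma$ in a quotient $Q$ of $\pi_1(M)$. Lift the generators of $\Gamma$ to $\pi_1(M)$, and evaluate the finitely many relators of $\Gamma$ on these lifts. Let $G$ be the quotient of $\pi_1(M)$ by the normal closure of the resulting elements. Then $G$ is finitely presented, and the embedding $\Gamma\to Q$ factors through $G$. So $\Gamma$ embeds in $G$, and the word problem in $G$ is unsolvable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thyp}]
Let $q\colon\pi_1(M)\to G$ be the quotient in Lemma~\ref{Lquot}, and apply Proposition~\ref{Pkey} with $z=1$. Denote the resulting Heegaard surface by $\Sigma_*$. Let $M=U\cup_\Sigma V$ be any splitting obtained from $\Sigma_*$ by zero or more stabilizations. By Remark~\ref{Rstab}, there is a computable family of handlebodies $W_w$ bounded by $\Sigma$ that has properties (1), (2) and (3) of the proposition. In particular, $U\cup W_w\cong M$ for every $w$.

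We claim that $W_w$ lies in the orbit of $W_1$ under the Goeritz group if and only if $w=1$ in $G$. One direction is property (3). Conversely, suppose an element of the Goeritz group takes $W_1$ to $W_w$. It extends to a homeomorphism of $M$, which induces an automorphism $\alpha$ of $\pi_1(M)$, defined up to conjugation. Let $N=\ker q$ and $N_w=q^{-1}(\ncl{w})$. By property (2), these are the kernels of the maps from $\pi_1(M)$ to $\pi(T_1)$ and $\pi(T_w)$. Hence $\alpha(N)=N_w\supseteq N$. Some positive power $\alpha^j$ is inner, so
\[
N\subseteq\alpha(N)\subseteq\alpha^2(N)\subseteq\dots\subseteq\alpha^j(N)=N .
\]
Thus $N_w=N$, which means that $w=1$ in $G$. This proves the claim.

It follows that $\Sigma_*$ and all its stabilizations have unsolvable orbit problem, even when the input is restricted to handlebodies $W$ with $U\cup W\cong M$. By Theorem~\ref{TRS}, every splitting of $M$ becomes a stabilization of $\Sigma_*$ after sufficiently many stabilizations. This proves part (1).

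Suppose now that $M$ is non-Haken. By Li's theorem \cite[Theorem 1.1]{L}, $M$ has only finitely many irreducible splittings $S_1,\dots,S_m$ up to isotopy. Since $M$ is irreducible, every reducible splitting of $M$ is stabilized \cite{W}. So every splitting of $M$ is obtained from some $S_i$ by zero or more stabilizations. By Theorem~\ref{TRS}, the surfaces $S_1,\dots,S_m$ and $\Sigma_*$ have a common stabilization, say of genus $g_*$. As stabilization is unique, every splitting of genus at least $g_*$ is a stabilization of $\Sigma_*$, and there are only finitely many splittings of smaller genus. This proves part (2).
\end{proof}

\begin{remark}
The exceptions in Theorem~\ref{Thyp} do occur. A splitting of Hempel distance at least four has finite Goeritz group \cite{J2}. Whether two cut systems determine the same handlebody is a word problem in a free group. Hence such a splitting has solvable orbit problem, and the problem becomes unsolvable after finitely many stabilizations.
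\end{remark}

\end{document}
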